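\documentclass[aps,pra,twocolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Engineering a gapped Laughlin liquid with two qubits per photon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many qubits a flat-band cavity array needs in order to hold a $\nu=1/2$ Laughlin liquid of photons. At flux $\alpha=1/4$ per plaquette, any evenly spread set of qubits occupying more than a quarter of the cavities is sufficient, while a quarter or fewer is not. The threshold is thus two qubits per photon. Above it, we prove that the two Laughlin states on a torus are the only ground states and that their gap is bounded below independently of the system size. The result holds for any strength of the repulsion, with arbitrary disorder above a minimum strength, and without projection onto a band. The threshold is half the qubit density required for every isolated pair of colliding photons to interact. The difference is made up by the correlations of the liquid itself.
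\end{abstract}
\maketitle

\section{Introduction}

A synthetic fractional quantum Hall (FQH) material is useful only if its many-body gap survives as the system grows. For photons this comes with a hardware cost, since every site on which they interact must carry a nonlinear element. It is therefore natural to ask how few such elements can sustain a gapped liquid.

Anderson \emph{et al.} \cite{Anderson} proposed microwave cavity arrays in which ferrites supply a flux $\alpha=1/4$ and superconducting qubits supply the repulsion. By exact diagonalization with up to four photons, they found a $\nu=1/2$ Laughlin state with a qubit on every site. They also observed that it survives when the qubits are removed from the ferrite sites. These layouts use eight and six qubits per photon. The lattice has since been built and coupled to a transmon \cite{Owens1,Owens2}, and two-photon Laughlin states have been made on other platforms \cite{Clark,Wang}.

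On the theoretical side, Kapit and Mueller showed that adding tunneling with Gaussian decay makes the lattice Laughlin state exact \cite{KM}; see Refs.~\cite{Ji,Herzog} for recent exact lattice models. In the continuum, a size-independent gap was recently proved for fermions \cite{OAI1,Scheer,Gao}, together with its stability under weak potentials \cite{OAI2}. Seidel and Tang have reported gap proofs for bosons \cite{ST}. The closest result for a nonuniform interaction is that of Liu and Zhu \cite{LZ}, who bound the gap of band-projected fermions by a multiple of the lowest energy in the interacting two-particle channel. A bound of this type requires that every pair in that channel cost energy. Since a pair sees twice the flux, pointlike interactions then need at least two sites per flux quantum \cite{Seip}, or four qubits per photon.

Here we prove a size-independent gap at every qubit density above \emph{one} per flux quantum, and show that this threshold cannot be lowered. We treat the full lattice Hamiltonian, with Kapit--Mueller tunneling and with all bands and site occupations retained. Between one and two qubits per flux quantum, some colliding pairs evade every qubit and cost no energy. To our knowledge no gap has been established in such a regime.

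The mechanism is a count of zeros. The amplitude for two photons to meet has two zeros per flux quantum. Each qubit pins one of them, and each additional photon pins two. At filling $1/2$ the photons use up half of the zeros, so the qubits need only exceed the other half. A pair can still escape where the liquid is depleted. The main work is to show that this costs energy elsewhere.

In Sec.~\ref{sec:blocks} we define the model, state the result, and carry out the count for exact ground states. In Sec.~\ref{sec:gap} we prove the gap. We first treat a reference interaction acting everywhere (Secs.~\ref{sub:ref} and \ref{sub:charge}). We then make the count quantitative (Secs.~\ref{sub:approx}--\ref{sub:sampling}) and exclude depleted regions (Secs.~\ref{sub:coarse} and \ref{sub:refill}). Section~\ref{sub:disorder} draws the consequences for disorder.

\section{Lattice building blocks\label{sec:blocks}}

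We consider an $L_x\times L_y$ square lattice on a torus with arbitrary boundary twists. The flux per plaquette is a rational number $0<\alpha\le1/4$, and the total flux $N_\phi=\alpha L_xL_y$ is even. The Laughlin state contains $N_0=N_\phi/2$ photons.

Sites $j,k$ are complex numbers with spacing $a=\sqrt{\pi\alpha}$. Area integrals use the measure $d^2z/\pi$, which counts flux quanta, and run over the torus unless marked otherwise. Distance on the torus is $d$. The letters $C,c$ denote positive constants depending only on $\alpha$ and the integer $\ell$ introduced below; further dependence is shown by a subscript. A term $o(1)$ vanishes as $\min(L_x,L_y)\to\infty$.

\subsection{Flat band and band projection}

Lowest Landau level (LLL) wavefunctions $\varphi(z)$ are entire functions times $e^{-|z|^2/2}$, with magnetic boundary conditions. Let $K$ be their reproducing kernel on the torus, and let $(E\varphi)_k=\sqrt\alpha\,\varphi(k)$. Poisson summation expresses $E^\dagger E$ as a sum of magnetic translations through distances $\pi|n|/a$, $n\in\mathbb Z^2$, with amplitudes $e^{-\pi|n|^2/2\alpha}$. Hence
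\begin{equation}
\|E^\dagger E-1\|\le\sum_{n\ne0}e^{-2\pi|n|^2}<0.0075.\label{eq:frame}
\end{equation}
The range of $E$ is a band of $N_\phi$ states, with projector $P$.

We allow any Hermitian tunneling matrix $t$ with $tP=0$ and $t\ge J(1-P)$, where $J>0$. The standard example is \cite{KM}
\[
t_{jk}=t_0(-1)^{x+y+xy}e^{-\frac\pi2(1-\alpha)(x^2+y^2)+i\,{\rm Im}(j\bar k)},
\]
where $j-k=a(x+iy)$, the diagonal is included, and periodic images are summed. Up to a gauge transformation this is the Gram matrix of coherent states at flux $\alpha-1$. At $\alpha=1/4$ the same Poisson sum gives $J\ge\frac43t_0(1-\sum_{n\neq0}e^{-2\pi|n|^2/3})>t_0/2$.

Let $b_k$ annihilate a photon, with $n_k=b_k^\dagger b_k$ and $N=\sum_kn_k$. We interpolate the band between the sites with the field
\[
\psi(z)=\sqrt{0.9925}\,\sum_k\big[(E^\dagger E)^{-1}E^\dagger\delta_k\big](z)\,b_k .
\]
The Neumann series for the inverse still converges when each translation is weighted by the exponential of half its length. The coefficients of $\psi$ are therefore bounded by $Ce^{-d(z,k)/2}$. The commutator $G(z,z')=[\psi(z),\psi^\dagger(z')]$ obeys
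\begin{equation}
\kappa K\le G\le K,\qquad\kappa=0.985,\label{eq:G}
\end{equation}
in the sense of positive kernels. On a site, $b_k$ is a fixed multiple of $\psi(k)$ plus $q_k=\sum_j(1-P)_{kj}b_j$. The number of photons outside the band is $N_\perp=\sum_kq_k^\dagger q_k$.

\subsection{Placing the qubits}

With qubits on a set of sites $S$, the Hamiltonian is
\begin{equation}
\mathcal H=\sum_{jk}t_{jk}b_j^\dagger b_k+\frac12\sum_{k\in S}U_kn_k(n_k-1),\label{eq:H}
\end{equation}
where $0<U\le U_k\le\infty$. Fix an integer $\ell$ with $\alpha\ell^2$ an integer. Our only assumption on the layout is
\begin{equation}
|S\cap\square|\ge\alpha\ell^2+1\label{eq:layout}
\end{equation}
for every square $\square$ of $\ell\times\ell$ sites. No periodicity is required.

Band states that vanish whenever two photons coincide exist only for $N\le N_0$. At $N=N_0$ they are the two Laughlin states \cite{HR}. These have zero energy, and we write $\Pi$ for their projector.

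\emph{Main result.} There are $c_*>0$ and $L_*$, depending only on $\alpha$ and $\ell$, such that Eq.~\eqref{eq:layout} and $L_x,L_y\ge L_*$ imply
\begin{equation}
\mathcal H\ge c_*\min(J,U)\,(1-\Pi)\quad\text{for all }N\ge N_0.\label{eq:main}
\end{equation}
Conversely, if $|S|\le N_\phi$ and $N_0\ge2$, there are zero-energy states of $N_0$ photons outside the Laughlin pair.

Equation~\eqref{eq:main} bounds both the neutral gap and the energy to add a photon. Taking $\ell$ large brings the number of qubits per photon, $2+2/(\alpha\ell^2)$, as close to two as desired.

The converse is immediate. If some band orbital vanishes on $S$, all photons can occupy it at no cost. Otherwise $|S|=N_\phi$, and the band has a basis of orbitals that are each nonzero on just one qubit. Products of $N_0$ distinct basis orbitals give $\binom{N_\phi}{N_0}>2$ zero modes.

For Eq.~\eqref{eq:main} it suffices to treat
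\[
H=\sum_kh_k,\qquad h_k=q_k^\dagger q_k+1_S(k)\,b_k^{\dagger2}b_k^2,
\]
since $\mathcal H\ge\min(J,U/2)H$.

\subsection{Counting zeros\label{sub:count}}

A zero mode of $H$ is a symmetric LLL function $\Psi$ that vanishes when two arguments sit on the same qubit. Let $p$ be the largest integer for which
\[
F(w)=\Psi(\underbrace{w,\dots,w}_{p},z_{p+1},\dots,z_N)
\]
is not identically zero, and suppose $p\ge2$. There are two kinds of forced zeros.

(1) $F$ has a double zero at each $z_i$. It vanishes there because $p$ is maximal. By symmetry, its first derivative is proportional to the derivative of $\Psi$ along the $(p+1)$-fold diagonal, which also vanishes.

(2) $F$ has a zero of order $p-1$ at each qubit. In the Taylor expansion of $\Psi$ about that site, no monomial can omit two of the first $p$ variables.

Since $F$ has $pN_\phi$ zeros on the torus, generic $z_i$ give
\[
2(N-p)+(p-1)|S|\le pN_\phi .
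\]
At $N=N_0$ this forces $|S|\le N_\phi+4$. Thus \emph{any} $2N_0+5$ qubits leave only the Laughlin ground states. Ordering polynomials by their largest cluster is a known technique \cite{FS}. On the sphere, the analogous count falls under known dimension formulas for linear systems \cite{SX,Laface}. Such counts give no control of the gap.

We will need an operator form of (1) and (2). For any LLL-type function, let $F^{(i)}(k)$ be the $i$th Taylor coefficient of its holomorphic factor, after $k$ is magnetically translated to the origin. If $i<2n+(p-1)1_S(k)$, then
\begin{multline}
b_k^n\,(\psi^p)^{(i)}(k)=\sum_{i'\le i}Y_{i'}\,(\psi^{p+1})^{(i')}(k)\\
+Y'q_k+1_S(k)\,Y''b_k^2,\label{eq:ideal}
\end{multline}
where the $Y$'s are fixed polynomials in $b_k$, $q_k$ and the coefficients $\psi^{(\cdot)}(k)$.

To see this, treat these commuting coefficients as free variables. A linear functional on their monomials of degree $p+n$ and total order $i$ is the same as a symmetric homogeneous polynomial $\Phi$ of degree $i$ in $p+n$ variables. Suppose the functional kills the ideal generated by the coefficients of $\psi^{p+1}$, and by $\psi(k)^2$ if $k\in S$. By (1) and (2), $\Phi(w,\dots,w,z_1,\dots,z_n)$ is divisible by $w^{(p-1)1_S(k)}\prod_r(w-z_r)^2$. This factor has degree above $i$, so the restriction vanishes. By finite-dimensional duality, $\psi(k)^n(\psi^p)^{(i)}(k)$ lies in the ideal. Substituting $\psi(k)\propto b_k-q_k$ gives Eq.~\eqref{eq:ideal}.

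\section{Establishing the many-body gap\label{sec:gap}}

We compare $H$ with a fictitious contact interaction acting at every point of the torus,
\[
V=\int B^\dagger(w)B(w),\qquad B(w)=\psi(w)^2 .
\]
No bound $V\le CH$ can hold for all photon numbers when $|S|<2N_\phi$. Indeed, the two-photon amplitudes $\Psi(w,w)$ span a space of dimension $2N_\phi$, so a nonzero one vanishes on $S$. The comparison must therefore use the condition $N\ge N_0$.

\subsection{A fully interacting reference\label{sub:ref}}

Write $V^2=\Gamma+V_4[1]$, where
\begin{align*}
\Gamma&=\iint B^\dagger(w)[B(w),B^\dagger(z)]B(z),\\
V_4[f]&=\iint f(d(w,z))\,B^\dagger(w)B^\dagger(z)B(z)B(w).
\end{align*}
We first show that on large tori
\begin{equation}
\Gamma+\tfrac25V_4[f_0]\ge\gamma V,\qquad\gamma=\tfrac1{200},\label{eq:local}
\end{equation}
with $f_0(d)=\min(1,Ce^{-d/2})$. The method, including the planar forms of Eqs.~\eqref{eq:exch} and \eqref{eq:occ}, is that of Seidel and Tang \cite{ST}. We carry it over to the torus and choose weights that leave room for the lattice correction in Eq.~\eqref{eq:G}.

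Fix a state $\Psi$. Let $I_l\ge0$ be the squared norm of the part of $\psi(z)B(w)\Psi$ with $l$ quanta in the relative coordinate $\sqrt{2/3}\,(z-w)$, the center of mass being integrated over the torus. Bose symmetry gives $I_1=0$. The $I_l$ grow at most polynomially, so the sums below converge absolutely.

Exchanging one member of a pair with a third photon maps the normalized relative coordinates $(u,r)$ to $(u+\sqrt3r,\sqrt3u-r)/2$. Its diagonal matrix element $x_m(l)$ in the state $u^mr^l$ therefore satisfies
\begin{equation}
\sum_lx_m(l)s^l=\frac{(s+1/2)^m}{(1+s/2)^{m+1}}.\label{eq:gen}
\end{equation}
In particular $x_0(l)=(-1/2)^l$. The operator
\[
V_3=4\iint K(w,z)B^\dagger(w)\psi^\dagger(z)\psi(w)B(z)
\]
thus has expectation value $2\sum_l(-1/2)^lI_l$.

For the first inequality let $e_m(u)=u^me^{-|u|^2/2}/\sqrt{m!}$ and
\[
A_m(z')=\frac1{\sqrt2}\int_{z\in\mathbb C}\psi^\dagger(z)\,e_m\Big(\frac{z-z'}{\sqrt2}\Big)B\Big(\frac{z+z'}2\Big).
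\]
Normal ordering $\int A_m^\dagger A_m\ge0$ and using $G\le K$ gives
\begin{equation}
\sum_lx_m(l)I_l\ge-(1+\epsilon_m)\langle V\rangle.\label{eq:exch}
\end{equation}
Here $\epsilon_m$ comes from the periodic images in $K$. A nonzero period $\xi$ contributes at most the oscillator overlap $e^{-|\xi|^2/4}|L_m(|\xi|^2/2)|$. Cauchy's estimate on the Laguerre generating function bounds this by $3(3/2)^me^{-|\xi|^2/20}$. Hence $\epsilon_m\le(3/2)^m\,o(1)$.

For the second inequality let $\beta(z)$ be the overlap of $B(\cdot)$ with the normalized planar pair orbital of angular momentum $11$ about $z$, so that $2\int\beta^\dagger\beta=V$. The integer inequality $n\le1+\binom n2$ gives
\[
\psi^\dagger(z)\psi(z)\le G(z,z)+\frac{B^\dagger(z)B(z)}{2G(z,z)}.
\]
Evaluate this in $\beta(z)\Psi$ and integrate. The eleven quanta divide binomially between the relative and center-of-mass motion, so
\begin{equation}
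\frac23\sum_l\pi_lI_l\le[1+o(1)]\langle V\rangle+1.1\langle V_4[f_0]\rangle,\label{eq:occ}
\end{equation}
with $\pi_l=\binom{11}l2^{11-l}/3^{11}$. In the last term we applied Cauchy--Schwarz to the integral defining $\beta$, with weight $\min(1,e^{r_0-|w-z|})$ and a large fixed $r_0$.

Now take the nonnegative weights $c_m=\delta_{m0}+2^{-m}Q(m)$, where
\[
Q=\frac{(m+2)(m-1)(m-6)(m-7)(m-11)(m-12)}{11088}.
\]
One has $Q(m)=\sum_{i=0}^6Q_i\binom mi$ with
\[
231\,Q_i=(-231,\,231,\,-81,\,-39,\,75,\,-50,\,15),
\]
so $\sum_mc_m=1+2\sum_iQ_i=71/231$. By Eq.~\eqref{eq:gen}, the differences $y_l=\sum_mc_mx_m(l)-(-1/2)^l$ have generating function $\frac43\sum_iQ_i[(1+2s)/3]^i$. They vanish for $l>6$, and for $l=0,\dots,6$,
\[
\frac{505197}{2^{l+2}}y_l=(-119340,41892,-6945,447,150,-60,15).
\]
The positive entries with $l\ne1$ are $y_3<0.0284$, $y_4<0.0191$ and $y_6<0.0077$. Since $\pi_3=\pi_4>0.238$ and $\pi_6>0.083$, we have $y_l\le\frac3{25}\pi_l$ for all $l\neq1$. Because $\frac{142}{231}+\frac9{25}<0.975$, Eqs.~\eqref{eq:exch} and \eqref{eq:occ} give
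\[
V_3\ge-0.975\,V-\tfrac25V_4[f_0].
\]

It remains to pass from $K$ to $G$ in the commutator $[B(w),B^\dagger(z)]=2G^2+4G\psi^\dagger(z)\psi(w)$. The kernel $M=G-\kappa K$ is positive, so $\iint MB^\dagger(w)\psi(w)\psi^\dagger(z)B(z)\ge0$. Subtracting four times this from $\Gamma$ leaves
\[
\Gamma\ge\kappa V_3+2\iint(\kappa^2K^2-M^2)B^\dagger(w)B(z),
\]
with pointwise squares of the kernels. The Schur product theorem gives $M^2\le(1-\kappa)^2K^2$, and $2K^2$ reproduces $B$ up to $o(1)$. The coefficient of $V$ is then at least $2\kappa-1-0.975\kappa-o(1)>0.009$. This proves Eq.~\eqref{eq:local}.

In particular $V^2\ge\gamma V$. As $V$ commutes with $N_\perp$,
\begin{equation}
V+N_\perp\ge\gamma(1-\Pi)\quad\text{for }N\ge N_0.\label{eq:refgap}
\end{equation}

\subsection{The cost of adding photons\label{sub:charge}}

We next show that there is a size-independent $\mu>0$ with
\begin{equation}
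N-N_0\le V/\mu+N_\perp.\label{eq:charge}
\end{equation}
It suffices to work within the band. Let $\Psi$ minimize $V-\mu N$ over all photon numbers, with energy $E_0$. A minimizer exists because $V$ grows quadratically with $N$. If $V\Psi=0$, then $\Psi$ has $N\le N_0$ and Eq.~\eqref{eq:charge} follows.

We form a trial state by removing a pair, $\chi=B(w)\Psi$, and then draining the photons around $w$. Loss channels have been used for related purposes in Refs.~\cite{OAI2,LZ}. The profile of the drain, as a function of distance from $w$, is
\[
\theta(d)=\min\{1,(r/d)^\varepsilon\}\min\{1,e^{1-d/r'}\}.
\]
Its gradient is bounded by $\omega=\theta[2\varepsilon/(d+r)+1/r']$. Given a small $\varepsilon$, choose $r$ and then $r'$ large. We then have $f_0\le\theta^2$, $\omega\le3\varepsilon\theta$ and $\int\omega^2\le C\varepsilon$, and $\ln\theta$ and $\ln\omega$ have slopes below $1/10$.

Pass $\chi$ through a beam splitter with transmission amplitude $T=P(1-\theta^2)P$ and discard the reflected photons. In normal-ordered expectation values this replaces $b$ by $Tb$. Put $X(z)=\|\chi\|^2+\|B(z)\chi\|^2$. The commutation relations and Cauchy--Schwarz give
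\begin{gather*}
\|\psi(z)\chi\|^2\le CX(z),\\
\|\psi(z)\psi(z')\chi\|^2\le C[X(z)+X(z')].
\end{gather*}
By analyticity, $X(z)$ is at most $C$ times its integral over the unit disk about $z$.

The beam splitter turns $\psi(z)$ into $(1-\theta^2)\psi(z)$ plus a combination of the $\psi(k)$ with coefficients at most $C\theta\omega e^{-d(z,k)/4}$, where $\theta$ and $\omega$ are evaluated at $z$. Hence $B(z)\chi$ becomes $(1-\theta^2)^2B(z)\chi+\chi'(z)$, with
\[
\|\chi'(z)\|^2\le C\theta^2\omega^2\int_{z'}e^{-d(z,z')/4}X(z').
\]
The squared norm of this sum is at most $(1-\theta^2)\|B(z)\chi\|^2+2\theta^{-2}\|\chi'(z)\|^2$. Since $P-T^2\le2P\theta^2P$, the number of photons lost is at most $C\int\theta^2X$. The drain therefore changes $\langle V-\mu N\rangle$ by at most
\[
-(1-C\varepsilon^2-C\mu)\int\theta^2\|B\chi\|^2+C\Big(\varepsilon+\mu\int\theta^2\Big)\|\chi\|^2 .
\]

Before the drain, the eigenvalue equation gives
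\[
\int_w\langle\chi|V-\mu N-E_0|\chi\rangle=\langle2\mu V-\Gamma\rangle .
\]
After the drain this quantity must be nonnegative. Choosing first $\varepsilon$ and then $\mu$ small, and using Eq.~\eqref{eq:local},
\[
0\le\big\langle-\Gamma-\tfrac12V_4[\theta^2]+\tfrac\gamma2V\big\rangle\le-\tfrac\gamma2\langle V\rangle .
\]
Thus $V\Psi=0$, as required.

\subsection{Approximate zeros\label{sub:approx}}

In an excited state the zeros of Sec.~\ref{sub:count} are only approximate. We handle them with a version of Jensen's formula, in the spirit of sampling theory \cite{Seip}. Magnetically translate any chosen point to the origin, and take a disk of large radius $R$ with Green's function
\[
g(z,k)=\ln\Big|\frac{R^2-\bar kz}{R(z-k)}\Big|\ge0 .
\]
Sums involving $g$ run over sites with $|k|\le R-2$. Let $\Omega$ consist of the points $|z|\le R-1$ at distance at least $a/4$ from every site.

Let $F$ be $e^{-p|z|^2/2}$ times an entire, vector-valued function. Given bounded integers $m_k\ge0$, define
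\[
u(z)=\sum_km_kg(z,k)-\frac p2(R^2-|z|^2).
\]
Then for $z\in\Omega$, with $k'=k+a/2$,
\begin{multline}
e^{u(z)}\|F(z)\|\le e^{CR}\oint\|F\|\\
+e^{CR}\sum_ke^{u(k')}\sum_{i<m_k}\|F^{(i)}(k)\|,\label{eq:disk}
\end{multline}
where the contour is $|z|=R$.

To prove this, divide the entire factor of $F$ by $e^{pR^2/2}\prod_k[R(z-k)/(R^2-\bar kz)]^{m_k}$. The quotient has norm $e^u\|F\|$, and $u=0$ on the contour. Apply Cauchy's formula with disks of radius $a/8$ removed around the sites. Only Taylor coefficients with $i<m_k$ contribute on the small circles. Outside them $|\nabla u|\le CR$, because $|\nabla g|\le2/|z-k|$. This gives Eq.~\eqref{eq:disk}. If the origin is not in $\Omega$, we reach it by the maximum principle on the circle of radius $a/2$ about the nearest site.

Set $4\delta=1/(\alpha\ell^2)$. Tile the plane with $\ell\times\ell$ squares, and let $S'\subset S$ contain exactly $\alpha\ell^2$ sites of each. Comparing sums with $\int g(z,\cdot)=(R^2-|z|^2)/2$ gives, on $\Omega$,
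\begin{equation}
\begin{split}
\sum_{k\in S'}g(z,k)&=\tfrac12(R^2-|z|^2)+O(R),\\
\sum_{k\in S}g(z,k)&\ge\tfrac{1+4\delta}2(R^2-|z|^2)-CR.
\end{split}\label{eq:sums}
\end{equation}

\subsection{Limiting the site occupation\label{sub:trunc}}

A cavity without a qubit can hold many photons, but large clusters cost energy wherever they sit. Fix an integer $p$ with $(p-1)(1+4\delta)>p$, and let $P_m$ project onto states with all $n_k\le m$.

Apply Eq.~\eqref{eq:disk} to $F=P_m\psi^p\Psi$ with $m_k=(p-1)1_S(k)$. By Eq.~\eqref{eq:sums}, $u\ge cR^2$ near the center. Square the inequality and integrate over centers. For a large fixed $R$, the contour term can be absorbed on the left.

Every remaining term contains $\psi(k)^2$ with $k\in S$. It therefore ends in $b_k^2$ or $q_k$, preceded by at most $p-1$ annihilators with summable coefficients. Following $P_m$, each annihilator has norm at most $\sqrt{m+p}$. Hence $\int\|F\|^2\le Cm^{p-1}\langle H\rangle$. Site values are bounded by local integrals, and $b_k^p$ differs from a multiple of $\psi(k)^p$ by terms ending in $q_k$. Therefore
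\[
\sum_k\|P_mb_k^p\Psi\|^2\le Cm^{p-1}\langle H\rangle .
\]
For even $m\ge4p$ the left side is at least $(m/4)^p\|(P_m-P_{m/2})\Psi\|^2$. Summing over $m=4p,8p,\dots$ gives
\begin{equation}
\|(1-P_*)\Psi\|^2\le C\langle H\rangle,\label{eq:trunc}
\end{equation}
where $P_*=P_{n_*}$ and $n_*=2p$.

Truncation raises the energy by at most a constant factor. It can only lower the interaction term. For the tunneling term, use $b_jP_*=P_*b_j-P_*b_j(1-P_*)$ and
\[
\sum_j\|P_*b_j(1-P_*)\Psi\|^2\le(n_*+1)\|(1-P_*)\Psi\|^2,
\]
which holds because $j$ must be the only overfull site. Thus $P_*HP_*\le CH$.

Since $\Pi\le P_*$, this bound and Eq.~\eqref{eq:trunc} reduce the main result to the range of $P_*$. We work there from now on. Annihilators preserve this space, commute with one another, and are bounded. Equations~\eqref{eq:refgap} and \eqref{eq:charge} remain valid for expectation values.

\subsection{Photons as substitutes for qubits\label{sub:sampling}}

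Fix a Lipschitz profile $\eta\ge0$, supported in the unit disk, with $\int\eta=1$ and $(1-\delta)\eta(z)\le2\ln(1/|z|)$ on that disk. A normalized truncated logarithm will do. The filling around $w$ is
\[
\nu_w=R^{-2}\sum_k\eta\big((k-w)/R\big)\,n_k .
\]
Let $\sigma_w$ be the function of $\nu_w$ that rises linearly from $0$ at $\frac12-\delta$ to $1$ at $\frac12-\frac\delta2$, and is constant elsewhere. We claim that for large $R$
\begin{multline}
B^\dagger(w)\sigma_wB(w)\le e^{-cR^2}\oint_{|z-w|=R}B^\dagger(z)B(z)\\
+C_R\sum_{|k-w|\le R}h_k .\label{eq:sampling}
\end{multline}
In words, the qubits detect any collision that occurs where the filling is close to $1/2$ or higher.

Take $w=0$ and introduce the operator-valued weight
\[
\hat u(z)=\sum_k[1_S(k)+2n_k]\,g(z,k)-(R^2-|z|^2).
\]
For a state $\Psi$ and a variable cluster size $p\ge2$, put
\[
Z_p=\sup_{z\in\Omega}\|e^{\hat u(z)}\psi(z)^p\Psi\|,\qquad\mathcal E^2=\sum_{|k|\le R}\langle h_k\rangle .
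\]
Project $\psi^p\Psi$ onto a definite occupation pattern in the disk, and apply Eq.~\eqref{eq:disk} with
\[
m_k=1_S(k)+2n_k+(p-2)1_{S'}(k).
\]
By Eq.~\eqref{eq:sums}, the resulting weight is $\hat u+O(R)$.

Consider the term at a site $k$ holding $n$ photons. Applying $b_k^n$ does not decrease its norm, and changes $\hat u(k')$ by $O(\ln R)$. Since $m_k\le2n+(p-1)1_S(k)$, Eq.~\eqref{eq:ideal} now applies. Sum the squares over patterns; at most $n_*+1$ patterns lead to the same pattern with $k$ emptied.

The terms ending in $q_k$ or $b_k^2$ contribute at most $C_R\mathcal E$. In the others, $e^{\hat u}Y_{i'}e^{-\hat u}$ has norm at most $C$, because annihilating a photon can only lower $\hat u$. Cauchy's estimate on $|z-k|=a/2$ then bounds these terms by $e^{CR}Z_{p+1}$. On the outer contour $\|\psi^p\Psi\|\le C\|B\Psi\|$. Altogether,
\begin{equation}
Z_p\le e^{CR}\Big(Z_{p+1}+\oint\|B\Psi\|\Big)+C_R\mathcal E.\label{eq:rec}
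\end{equation}

This recursion stops after a number of steps independent of $R$. Once $(p-1)(1+4\delta)-p\ge(1+2n_*)/\alpha$, the choice $m_k=(p-1)1_S(k)$ already gives a weight of at least $\hat u-CR$. Only qubit zeros are used, so Eq.~\eqref{eq:rec} holds without $Z_{p+1}$. Iterating downward,
\[
Z_2\le e^{CR}\oint\|B\Psi\|+C_R\mathcal E .
\]
Wherever $\sigma_0\ne0$, and for $z\in\Omega$ with $|z|\le1$,
\[
\hat u(z)\ge\frac{R^2}2\big[1+4\delta+(1-\delta)(1-2\delta)-2\big]-CR .
\]
The bracket is at least $\delta$, which proves Eq.~\eqref{eq:sampling}. The proof applies equally on the infinite lattice.

\subsection{Coarse-grained density\label{sub:coarse}}

Let $v_k$ be the integral of $B^\dagger B$ over the unit cell at $k$, let $v_*$ be a uniform bound on its norm, and set $c_0=\alpha\delta/(2v_*)$. The Laughlin density is $\bar n=\alpha/2$.

For every $\varepsilon>0$ there is a $C_\varepsilon$ such that, on all tori with sides at least $C_\varepsilon$ and for all weights $f_k\ge0$,
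\begin{multline}
\sum_kf_k(n_k-\bar n+c_0v_k)\le\sum_kf_k(\varepsilon+C_\varepsilon h_k)\\
+C_\varepsilon\sum_{\langle jk\rangle}|f_j-f_k|.\label{eq:coarse}
\end{multline}

Suppose this fails for $C_\varepsilon=1,2,\dots$, and normalize $\sum f_k=1$. The left side is bounded, so $\sum f_k\langle h_k\rangle$ and $\sum|f_j-f_k|$ tend to zero. Regard the layout $S$ as one classical bit per site. Translate each offending state and layout so that $k$ moves to the origin, and average with weights $f_k$. We use number-conserving observables, on which magnetic translations commute.

A subsequence converges to a translation-invariant state of the infinite lattice. It obeys Eq.~\eqref{eq:layout} and has $\langle h_k\rangle=0$ and $\langle n_k-\bar n+c_0v_k\rangle\ge\varepsilon$. Invariant states with admissible layouts and $\langle h_k\rangle=0$ form a closed face of the set of invariant states. We may therefore take the state to be extremal, in which case spatial averages do not fluctuate \cite{BR}. Let $\nu=\langle n_k\rangle/\alpha$.

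If $\nu\le\frac12-\frac\delta2$, then $\langle n_k-\bar n+c_0v_k\rangle\le0$ by the choice of $c_0$.

If $\nu>\frac12-\frac\delta2$, then $\sigma_w\to1$ in mean square as $R\to\infty$, while $\|[\sigma_w,B(w)]\|\to0$. Equation~\eqref{eq:sampling} gives $\langle v_k\rangle=0$. Restrict the state to a large $L\times L$ square and regard that square as a torus. There $\langle V+N_\perp\rangle=O(L)$, so Eq.~\eqref{eq:charge} gives $\langle n_k\rangle\le\bar n$.

Both cases contradict $\varepsilon>0$, which proves Eq.~\eqref{eq:coarse}.

\subsection{Refilling depleted regions\label{sub:refill}}

The error in Eq.~\eqref{eq:coarse} grows with the area, so it cannot give a gap directly. We apply it only in the neighborhood of a collision. Define
\begin{gather*}
W=\int B^\dagger(w)\sigma_wB(w),\\
\mathcal K=W+\Lambda H-\lambda\sum_k\Big(n_k-\bar n+\frac{c_0}4v_k\Big).
\end{gather*}
We show that $\mathcal K\ge0$ on large tori, for constants $0<\lambda\le1$, $\Lambda\ge2$ and $R$ chosen in that order.

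Suppose instead that the ground state $\Psi$ of $\mathcal K$, taken over all photon numbers, has energy $E_0<0$. Equation~\eqref{eq:charge} gives
\begin{equation}
\langle W+H\rangle<\lambda(c_0/4+1/\mu)\langle V\rangle,\label{eq:small}
\end{equation}
so $\langle V\rangle>0$. Define the average conditioned on a collision,
\[
[\![O_w]\!]=\frac1{\langle V\rangle}\int_w\langle B^\dagger(w)O_wB(w)\rangle .
\]
Then $[\![\sigma_w]\!]\le C\lambda$. Since $\nu_w\le\frac12-\frac\delta2+C\sigma_w$, we can fix $\lambda$ so that $\langle H\rangle\le\langle V\rangle$ and $[\![\nu_w]\!]\le\frac12-\frac\delta3$. With $\eta_k=\eta((k-w)/R)$, collisions are thus surrounded by a deficit
\begin{equation}
\Big[\!\!\Big[\sum_k\eta_k(\bar n-n_k)\Big]\!\!\Big]\ge\frac\delta4R^2\label{eq:deficit}
\end{equation}
for large $R$.

Removing the colliding pair costs little:
\begin{equation}
[\![\mathcal K-E_0]\!]=\frac1{\langle V\rangle}\int_w\langle B^\dagger(w)[\mathcal K,B(w)]\rangle\le C\Lambda.\label{eq:remove}
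\end{equation}
The number operator contributes $2\lambda$. Every other term of $\mathcal K$ has the form $A^\dagger\sigma A$, where $A$ is $B(z)$, $q_k$ or $b_k^2$, and $\sigma$ is $1$ or $\sigma_z$. Its commutator with $B(w)$ is $[A^\dagger\sigma,B(w)]A$. The norm of $[A^\dagger,B(w)]$ decays exponentially with distance. Also $\|[\sigma_z,b_k]\|\le CR^{-2}$, and this commutator vanishes for $|k-z|>R$. These norms are integrable uniformly in $R$. Cauchy--Schwarz and $\langle H\rangle\le\langle V\rangle$ then give Eq.~\eqref{eq:remove}.

We now fill the deficit. Let $D_i$ be the disk of radius $iR$ about $w$, let $V(D_i)=\sum_{k\in D_i}v_k$, and put
\[
\mathcal V_i=R^2+[\![V(D_i)]\!],\qquad R^2\le\mathcal V_i\le Ci^2R^2 .
\]
In $B(w)\Psi$, discard the contents of the cavities in $D_i$ and insert a piece of Laughlin liquid. For this piece, take the reduced state of a Laughlin state on a lattice translate of $D_i$, magnetically translate it back, and average over translates. It has density exactly $\bar n$. The new values of $\langle h_k\rangle$ and $\langle v_k\rangle$ decay exponentially into the disk. Outside the disk, their changes decay exponentially.

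The terms of $W$ inside $D_i$ are now exponentially small away from its edge. Outside $D_{i+1}$ the factors $\sigma_z$ are unaffected. In between we use $0\le\sigma_z\le1$. The conditional average of $W$ therefore rises by at most $\mathcal V_{i+1}-\mathcal V_i+CiR$.

Up to $C\Lambda iR$, the rest of $\mathcal K$ changes by
\[
\Big[\!\!\Big[\sum_{k\in D_i}\Big\{\lambda\Big(n_k-\bar n+\frac{c_0}4v_k\Big)-\Lambda h_k\Big\}\Big]\!\!\Big].
\]
Apply Eq.~\eqref{eq:coarse} with $f_k=1-\eta_k/(2\max\eta)$ on $D_i$ and $f_k=0$ elsewhere. Note that $f_k\ge1/2$ on $D_i$. If $\Lambda\ge C_\varepsilon$, then by Eq.~\eqref{eq:deficit} this change is at most
\[
-\frac{\lambda c_0}4[\![V(D_i)]\!]-\frac{\lambda\delta R^2}{8\max\eta}+C\varepsilon i^2R^2+C\Lambda iR .
\]
The first two terms are at most $-2c_1\mathcal V_i$, with $c_1>0$ independent of $\varepsilon$, $\Lambda$ and $R$.

Because $\mathcal V_i/R^2$ grows at most quadratically, there is an $i\le i_*$ with $\mathcal V_{i+1}\le(1+c_1)\mathcal V_i$. The bound $i_*$ is also independent of $\varepsilon$, $\Lambda$ and $R$. For this $i$, including Eq.~\eqref{eq:remove}, the refilled state has
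\[
\langle\mathcal K\rangle-E_0\le-c_1R^2+C\varepsilon i_*^2R^2+C\Lambda i_*R .
\]
Choose $\varepsilon$ small, then $\Lambda=\max(2,C_\varepsilon)$, and then $R$ large. The right side becomes negative, which is impossible. Hence $\mathcal K\ge0$.

Finally, integrating Eq.~\eqref{eq:sampling} gives $W\le C_RH+2\pi Re^{-cR^2}V$. We take $R$ large enough that the last coefficient is below $\lambda c_0/8$. Then $\mathcal K\ge0$ implies
\begin{equation}
N-N_0+\frac{c_0}8V\le CH .\label{eq:final}
\end{equation}
For $N\ge N_0$ this gives $V+N_\perp\le CH$. Equation~\eqref{eq:refgap} and the reduction of Sec.~\ref{sub:trunc} complete the proof of Eq.~\eqref{eq:main}.

\subsection{Robustness to disorder\label{sub:disorder}}

The constant $c_*$ does not depend on the individual $U_k$ or on the positions of the qubits. Interaction disorder of any size is therefore harmless, provided the sites with $U_k\ge U$ still satisfy Eq.~\eqref{eq:layout}. The remaining qubits may be arbitrarily weak or dead, since they add nonnegative terms that annihilate the Laughlin states.

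At $\alpha=1/4$, removing the qubits from the ferrite sites leaves three in each $2\times2$ cell, whereas two suffice. For flat-band tunneling, this extends the few-photon observation of Ref.~\cite{Anderson} to all large sizes. Any pattern of five qubits repeated in every $4\times4$ cell also suffices.

The bound is uniform in the boundary twists, so the gap stays open throughout flux insertion. Restriction to the lattice identifies the bundle of ground states with that of the continuum Laughlin pair. Its many-body Chern number therefore has magnitude one, or $1/2$ per state \cite{NTW}.

\section{Discussion}

We have shown that a flat-band cavity array supports a gapped $\nu=1/2$ Laughlin liquid at every evenly spread qubit density above two per photon, and that no smaller number isolates the Laughlin states. This is a factor of three below the sparsest layout of Ref.~\cite{Anderson}. It is also a factor of two below the limit of any argument requiring each isolated colliding pair to cost energy. For example, a $40\times40$ array at $\alpha=1/4$ holds 200 photons. The layouts of Ref.~\cite{Anderson} would use 1600 or 1200 qubits, while any 405 already single out the Laughlin pair.

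The result has definite limits. The constants $c_*$ and $L_*$ come partly from a compactness argument, so we do not obtain a useful numerical value for the gap. We expect it to become small near the threshold, and a practical layout will have to balance it against photon loss. The band must be exactly flat, which requires couplers beyond the nearest-neighbor design of Ref.~\cite{Anderson}. We have not proved stability under truncating these couplers, under disorder in the cavity frequencies, or with open boundaries. Equation~\eqref{eq:final}, which controls both collisions and excess charge by the physical energy, is a natural starting point for those questions.

\begin{thebibliography}{99}
\bibitem{Anderson} B. M. Anderson, R. Ma, C. Owens, D. I. Schuster, and J. Simon, Phys. Rev. X \textbf{6}, 041043 (2016); arXiv:1605.03177.
\bibitem{Owens1} C. Owens \emph{et al.}, Phys. Rev. A \textbf{97}, 013818 (2018); arXiv:1708.01651.
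\bibitem{Owens2} J. C. Owens \emph{et al.}, Nat. Phys. \textbf{18}, 1048 (2022); arXiv:2109.06033.
\bibitem{Clark} L. W. Clark, N. Schine, C. Baum, N. Jia, and J. Simon, Nature \textbf{582}, 41 (2020).
\bibitem{Wang} C. Wang \emph{et al.}, Science \textbf{384}, 579 (2024); arXiv:2401.17022.
\bibitem{KM} E. Kapit and E. Mueller, Phys. Rev. Lett. \textbf{105}, 215303 (2010).
\bibitem{Ji} G. Ji and J. Wang, \emph{Generalized model fractional quantum Hall states on lattices}, arXiv:2605.13978.
\bibitem{Herzog} J. Herzog-Arbeitman, R.-H. Liu, J. Hu, and C. Fang, \emph{Exact fractional Chern insulators from Hubbard interactions}, arXiv:2611.25010.
\bibitem{OAI1} OpenAI, \emph{A Fock-space inequality and the Laughlin spectral gap}, preprint, github.com/openai/math (2026).
\bibitem{Scheer} M. G. Scheer and E. Khalaf, \emph{A hierarchy of exact lower bounds on the Laughlin spectral gap}, arXiv:2610.18854.
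\bibitem{Gao} Q. Gao, \emph{Improving the lower bound on the Laughlin gap: An SDP search}, arXiv:2610.12700.
\bibitem{OAI2} OpenAI, \emph{Uniform stability of the spherical Laughlin gap}, preprint, github.com/openai/math (2026).
\bibitem{ST} A. Seidel and X. Tang, \emph{A spectator-oscillator proof of a spectral gap for the bosonic Moore--Read parent Hamiltonian}, arXiv:2612.41373, Secs. I\,D and I\,F.
\bibitem{LZ} Y. Liu and Z. Zhu, \emph{Bounding the Laughlin gap from quantum geometry and two-particle energies}, arXiv:2611.17871.
\bibitem{Seip} K. Seip, J. Reine Angew. Math. \textbf{429}, 91 (1992); K. Seip and R. Wallst\'en, \emph{ibid.} \textbf{429}, 107 (1992); Yu. I. Lyubarskii, Adv. Soviet Math. \textbf{11}, 167 (1992).
\bibitem{HR} F. D. M. Haldane and E. H. Rezayi, Phys. Rev. B \textbf{31}, 2529 (1985).
\bibitem{FS} A. V. Stoyanovsky and B. L. Feigin, Funct. Anal. Appl. \textbf{28}, 55 (1994); E. Ardonne, R. Kedem, and M. Stone, J. Phys. A \textbf{38}, 617 (2005).
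\bibitem{SX} B. Sturmfels and Z. Xu, J. Eur. Math. Soc. \textbf{12}, 429 (2010).
\bibitem{Laface} A. Laface, E. Postinghel, and L. J. Santana S\'anchez, \emph{On linear systems with multiple points on a rational normal curve}, arXiv:2205.04184.
\bibitem{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 1}, 2nd ed. (Springer, 1987), Sec. 4.3.
\bibitem{NTW} Q. Niu, D. J. Thouless, and Y.-S. Wu, Phys. Rev. B \textbf{31}, 3372 (1985).
\end{thebibliography}

\end{document}
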